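\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\QH}{\mathbb{H}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bQ}{{\bar Q}}
\newcommand{\smsh}{\wedge}
\newcommand{\rtarr}{\longrightarrow}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hb}{Hb}
\DeclareMathOperator{\Spec}{Spec}

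\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}

\title[The periodicities of higher real $K$-theories]{The periodicities of quaternionic and cyclic higher real $K$-theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the representation spheres by which a Lubin-Tate spectrum is periodic, for every prime, every height, and every finite subgroup of the stabilizer group. For $Q_8$, this gives new periodicities at the heights $h=6,10,14,\dots$ and shows that the least period of $E^{hQ_8}$ is $2^{h+4}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $E$ be a Lubin-Tate spectrum of height $h$ at a prime $p$, and let $G$ be a finite subgroup of the Morava stabilizer group $\St$. The spectra $E^{hG}$, known as higher real $K$-theories, are the basic approximations to the $K(h)$-local sphere. A virtual representation $V\in RO(G)$ is a {\bf periodicity} if $S^V\smsh E\simeq E$ as $G$-equivariant $E$-modules. The periodicities form a lattice $\LL_G$, and $RO(G)/\LL_G$ is the part of the Picard group of $E^{hG}$ that is generated by representation spheres. The first example is Real $K$-theory, with periodicities $1+\sigma$ and $8$. The former led Dugger \cite{Dug} to the slice filtration. A height 4 analogue of the latter is one of the steps in the work of Hill, Hopkins, and Ravenel on the Kervaire invariant \cite{HHR}.

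The lattice $\LL_G$ is known for $G=C_2$ \cite{HS,HLS}, at height $p-1$ \cite{HMS}, and for $C_4$ at height 2 \cite{BBHS}. The group $Q_8$ was studied at height 2 in \cite{BGHS} and \cite{DKLLW}. For general heights at $p=2$, the strongest result is that of Duan, Hill, Li, Liu, Shi, Wang, and Xu \cite{DHLLSWX}, which builds on \cite{DLS} and \cite{MSZ}. Using slices and norms, they show that $E^{hG}$ is $2^{h+1}|G|$-periodic and construct a sublattice of finite index in $\LL_G$, leaving the full lattice undetermined. Less is known at odd primes. For example, the recent solution of the 3-primary Kervaire problem \cite{OAI} leaves open the conjectured 972-periodicity of $E^{hC_9}$ at height 6 \cite[Conjecture~0.1]{BR}.

The only noncyclic finite $p$-subgroup of $\St$ is $Q_8$, which occurs when $p=2$ and $h=2m$ with $m$ odd. With a view toward these heights, Guillou and Slone \cite{GS} computed the $Q_8$-slices of $\Sigma^nH\underline{\Z}$. But there is no $Q_8$-analogue of the slice theorem of \cite{HHR} (see \cite{DLS,DKLLW}), and this has been an obstacle to computations above height 2.

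\medskip

In this article we determine $\LL_G$ in all cases. If $g\in\St$ has order $p^i>1$, then $1-g$ is an isogeny of the formal group, of degree
\[ \deg(1-g)=p^{h/(p^i-p^{i-1})}. \]
For a $p$-subgroup $H\leq G$ and $V\in RO(G)$ with character $\chi_V$, put
\[ \eta_H(V)=\frac1{2|H|}\sum_{1\neq g\in H}\frac{\chi_V(g)}{\deg(1-g)}. \]
The notation reflects the resemblance to eta invariants of spherical space forms.

\begin{thm}\label{Main}
Let $G\leq\St$ be a finite $p$-group, at any prime and any height. Then $V\in RO(G)$ is a periodicity if and only if $\dim V$ is even and $\eta_H(V)$ is an integer for every subgroup $H\leq G$.
\end{thm}

An arbitrary finite subgroup reduces to its Sylow subgroup (Proposition~\ref{General}). For integer suspensions the result is as follows.

\begin{cor}\label{Period}
Let $G\leq\St$ be a finite group of order divisible by $p$. The least positive degree of a unit in $\pi_*E^{hG}$ is $2p^{h/(p-1)}|G|$.
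\end{cor}

For $Q_8$, with sign representations $\sigma_1,\sigma_2,\sigma_3$ and regular representation $\rho$, we obtain an explicit basis.

\begin{thm}\label{MainQ}
Let $p=2$ and $h=2m$ with $m$ odd. Then $\LL_{Q_8}$ has the basis
\[ \rho,\qquad 2^{m+1}(1-\sigma_i)\quad(i=1,2,3),\qquad 2^{h+2}+2^{m-1}(4+\QH), \]
and
\[ RO(Q_8)/\LL_{Q_8}\cong \Z/2^{h+4}\oplus(\Z/2^{m+1})^2\oplus\Z/2^{m-1}. \]
\end{thm}

Thus the sublattice of \cite[Theorem~C]{DHLLSWX} has index 16 in $\LL_{Q_8}$ at every such height.

We use no slices, and no differentials apart from those found for $C_2$ by Hahn and Shi \cite{HS}. To produce periodicities, we study the $J$-homomorphism to the spectrum of units of $E$. As in \cite{Rezk} and \cite{AHR}, this spectrum is built from a truncated piece, a rational piece, and $h$ layers which are $E$-modules. Counting the layers shows that $J$ kills the $K$-theory Euler class of any complex representation of dimension $h+1$. A variant for $SU$-representations supplies the last generator in Theorem~\ref{MainQ}.

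To exclude further periodicities, we take the Euler characteristic, over one period, of the Tate construction on a connective cover of $E$. A shorter period would make it divisible by $p$. The homotopy groups in question have infinite length, so we replace length by a $p$-adic Lefschetz number of an element of $\St$ commuting with $G$. For cyclic groups we evaluate it with the Gross-Hopkins period map. For $Q_8$ no commuting element has isolated fixed points, and we pass from the cyclic subgroups to $Q_8$ by a localization argument. Our use of a finite complex to compute Euler characteristics is modelled on the descent arguments of \cite{CMNN}. See \cite{CH} for different Euler characteristics attached to higher real $K$-theories.

\subsection{Notation}

The residue field $k=E_0/\fm$ is algebraically closed; for the comparison with finite fields see \cite[Proposition~3.3]{DHLLSWX}. We write $W=W(k)$, and $\Omega$ is an algebraic closure of $W[1/p]$. The group $\St$ is the unit group of the maximal order in a central division algebra $D$ of degree $h$ over $\Q_p$.

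Unless stated otherwise, $G\leq\St$ is a nontrivial finite $p$-group. It is then cyclic or $Q_8$ \cite{Hewett}, and $f=h/(p-1)$ is an integer. We abbreviate $Q_8$ to $Q$, and write $Z$ for its center and $\bQ=Q/Z$. For a complex representation $M$, we write $M_\R$ for the underlying real representation and $\lambda_{-1}M=\sum(-1)^i\Lambda^iM$.

A $G$-spectrum always means a spectrum with $G$-action, and $\pi_V^GR=[S^V,R]^G$. Thus $V$ is a periodicity exactly when some element of $\pi_V^GE$ becomes a unit in $\pi_*E$. If $\dim V=0$, we fix a nonequivariant identification $S^V\simeq S^0$, and an {\bf $R$-orientation} of $V$ is an element of $\pi_V^GR$ with underlying class $1$. The $R$-orientable $V$ form a group.

\subsection{Organization}

Section~\ref{sec:background} collects facts about $E$ and about the invariants $\eta_H$. We construct periodicities in Section~\ref{sec:orientations}. Section~\ref{sec:Lefschetz} is purely algebraic and defines the Lefschetz numbers. These give the lower bound for cyclic groups in Section~\ref{sec:cyclic} and for $Q_8$ in Section~\ref{sec:Q8}. In Section~\ref{sec:lattices} we deduce the results stated above and give examples.

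\section{Background}\label{sec:background}

\subsection{Background for $G$-spectra}

Let $a\colon S^0\to T$ be the cofiber of $G_+\to S^0$, and let $T^j$ be the $j$-fold smash power. Nonequivariantly, $T$ is a wedge of circles and $a$ is null. A $G$-map $B\to N$ which is nonequivariantly null extends over $T\smsh B$. Hence if $N$ is $j$-connective, every $G$-map $S^0\to N$ extends over $T^j$.

Following \cite{MNN}, we say that $N$ has {\bf exponent} at most $c$ if it is a retract of a $G$-spectrum having a filtration with $c$ layers, each a retract of an induced spectrum $G_+\smsh N'$. Since induced spectra are also coinduced, induction on $c$ shows that in this case
\begin{equation}\label{ghost}
(a^c)^*\colon [T^c\smsh B,N]^G\rtarr[B,N]^G\quad\text{is zero for all }B.
\end{equation}

\subsection{Background for Lubin-Tate spectra}

The first result is due to Hopkins and Ravenel \cite[Section~8.3]{Rav}; see also the appendix by Meier, Naumann, and Noel in \cite{CMNN}.

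\begin{prop}\label{X}
There is a nonzero $p$-local finite spectrum $X$ with even cells such that, as an equivariant $E$-module, $E\smsh X$ is a wedge of copies of $G_+\smsh E$.
\end{prop}

\begin{proof}
We recall the construction. For large $v$, the subgroup $C\leq G$ of order $p$ acts nontrivially on $k\otimes E_0(\mathbb{CP}^{v-1})\cong k^v$. Smith's idempotent \cite[Appendix~C]{Rav} splits off a summand $X$ of a smash power of $\mathbb{CP}^{v-1}_+$ for which $k\otimes E_0X$ is the Steinberg module of $GL_v$. This is free over $C$, as $C$ is conjugate into $GL_v(\F_p)$. By Chouinard's theorem it is free over $G$. Lift a basis and apply Nakayama's lemma.
\end{proof}

\begin{cor}\label{MUfree}
If $N$ is an equivariant $E$-module, then $F(MU,N)$ has exponent at most 1.
\end{cor}

\begin{proof}
The spectrum $MU\smsh DX$ is a wedge of suspensions of $MU_{(p)}$. So a suspension of $F(MU,N)$ is a retract of $F(MU,N\smsh X)$, and $N\smsh X=N\smsh_E(E\smsh X)$ is induced.
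\end{proof}

Let $S=S_G=\pi_0E^{hG}$, and let $\fn$ be the kernel of $S\to E_0$. The spherical Witt vectors \cite[Example~5.2.7]{Lurie} make $S$ a $W$-algebra.

\begin{prop}\label{S}
The homotopy fixed point spectral sequence of $E$ collapses at a finite page with a horizontal vanishing line. The ring $S$ is complete, local, and Noetherian, and $E_0$ is finite over it. The ideal $\fn$ is nilpotent, and $S/\fn$ contains the $p^N$th power of every element of $E_0^G$, for some $N$. For $s\in S$ we have $\pi_V^G(E[1/s])=(\pi_V^GE)[1/s]$.
\end{prop}

\begin{proof}
By Proposition~\ref{X} and the thick subcategory theorem, $E$ lies in the thick subcategory of equivariant $E$-modules generated by $G_+\smsh E$. Hence $(-)^{hG}$ preserves colimits of such modules, which gives the last claim. Also $E$ has finite exponent, which gives the first claim \cite{MNN}, and so $\fn$ is nilpotent. The finitely many differentials are derivations with targets killed by $|G|$, so $p^N$th powers survive.

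Choose $x_1,\dots,x_r\in S$ whose images generate, with $p$, an $\fm$-primary ideal of $E_0$. All spectra in the homotopy fixed point tower are $(p,x)$-complete. So the spectral sequence is one of $W[[x]]$-modules, and its terms are finitely generated. Thus $S$ is finite over $W[[x]]$. It is local because $E_0$ is.
\end{proof}

\begin{prop}\label{CM}
Let $\xi$ be a ring homomorphism from $E_0$ to an algebraically closed field of characteristic $p$.
\begin{enumerate}
\item Any such homomorphism agreeing with $\xi$ on $S$ is $\xi g$ for some $g\in G$.
\item If the $\Q_p$-algebra generated by $\{x\in\St:\xi x=\xi\}$ contains a field of degree $h$, then $\ker\xi=\fm$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), the two maps agree on $E_0^G$ by Proposition~\ref{S}, so they are conjugate. In (2), each such $x$ lifts uniquely to an automorphism of the universal deformation over $E_0/\ker\xi$. So a field of degree $h$ embeds in the endomorphism algebra of the formal group at $\xi$, whose height must then be $h$.
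\end{proof}

At the prime 2 we need one computation. It is carried out over $\F_{2^h}$ in \cite[Theorem~1.2]{HS}, and the spectral sequence over $k$ is obtained by flat base change.

\begin{thm}[Hahn-Shi]\label{HahnShi}
For $p=2$ and $C_2=\{\pm1\}$, the regular representation $1+\sigma$ is a periodicity, and $\pi_0E^{hC_2}\to E_0$ is an isomorphism.
\end{thm}

\subsection{Background for cyclic groups and $Q_8$}

Let $\Lambda_G\subset RO(G)$ consist of the $V$ of even dimension for which all $\eta_H(V)$ are integers. Theorem~\ref{Main} says that $\LL_G=\Lambda_G$. For any $V$ of even dimension we have $\eta_H(V)\in\Z[1/p]$. Indeed, the sum of a complex character over the elements of a given order is an integer, and $V$ underlies a virtual complex representation if $p$ is odd.

Let $M$ be the $h$-dimensional complex representation which is a multiple of the sum of all faithful characters if $G$ is cyclic, and is $m\QH$ if $G=Q$. Then $\lambda_{-1}M$ has character
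\[ \det(1-g\mid M)=\deg(1-g)\qquad(g\neq1). \]

\begin{prop}\label{Generators}
The lattice $\Lambda_G$ is generated by $\rho$ (by $2\rho$ if $p$ is odd) and the following elements of dimension zero, where $L$ runs through the one-dimensional complex representations:
\begin{enumerate}
\item $\lambda_{-1}(M\oplus L)_\R$;
\item $(L-L^j)_\R$, for $j$ prime to $p$;
\item if $G=Q$, the element with complexification $\lambda_{-1}(M\oplus\QH)=(2-\QH)^{m+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Element (3) exists because $2-\QH$ is quaternionic and $m+1$ is even. Let $H\neq1$. Then $\eta_H$ vanishes on $\rho$ and on (2), and it is $1$ on (3). On (1) it is $0$ if $L$ is trivial on $H$, and $1$ otherwise.

For cyclic $G$, the elements (1) therefore span all integer vectors $(\eta_H)_{H\neq1}$. For $Q$, there is the relation
\[ 2\eta_Q+\eta_Z=\sum_{|H|=4}\eta_H. \]
The elements (1) span its integer solutions with $\eta_Z=0$, and (3) has $\eta_Z=1$.

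It remains to treat $V$ with all $\eta_H(V)=0$. Then $\chi_V$ sums to zero over the generators of each nontrivial cyclic subgroup, so $\dim V^H=\dim V/|H|$ for all $H$. Thus all fixed point dimensions of $V-(\dim V^G)\rho$ vanish, and this element is a combination of elements (2). If $p$ is odd, then $\dim V^G$ is even because $\dim V$ is.
\end{proof}

Let $U$ be a faithful representation by rotations of the plane if $G$ is cyclic, and let $U=\QH$ if $G=Q$. With $d=\dim_\R U$, put
\[ P_G=2p^{f-1}|G|,\qquad V_G=\frac{P_G}{pd}\,(d-U). \]

\begin{prop}\label{VG}
For $1\neq H\leq G$ we have $\eta_H(V_G)\equiv[G:H]/p\pmod\Z$. Both $pV_G$ and $V_G+\frac{|G|}p(\lambda_{-1}M)_\R$ lie in $\Lambda_G$.
\end{prop}

\begin{proof}
For cyclic $G$ and $|H|=p^j$,
\[ \eta_H(V_G)=[G:H]\Big(\frac1p+\sum_{i=2}^j(p-1)\,p^{\,f+i-3-f/p^{i-1}}\Big), \]
and the exponents are nonnegative since $p^{i-1}$ divides $f$. For $G=Q$ we have $\eta_H(V_G)=4/|H|+2^{m+1}(|H|-2)/|H|$. The last claim follows from $\eta_H((\lambda_{-1}M)_\R)=1-1/|H|$.
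\end{proof}

\section{Orientations}\label{sec:orientations}

In this section $(R,n)$ denotes either $(E,h)$ or $(E[1/s],h-1)$, where $s$ lies in the maximal ideal of $S$. In both cases $R$ is an $L_n$-local $E_\infty$-ring with $G$-action and even homotopy, and $R$ kills finite spectra of type $n+1$. Let $Y=\tau_{\geq1}gl_1R$. Subtracting 1 gives an equivalence of pointed $G$-spaces
\begin{equation}\label{units}
\Omega^\infty Y\simeq\Omega^\infty\tau_{\geq1}R.
\end{equation}
We write $L_n^f$ for finite localization.

\subsection{The spectrum of units}

The next result is a form of the discrepancy theorem of Ando, Hopkins, and Rezk \cite[Theorem~4.11]{AHR}.

\begin{prop}\label{Discrepancy}
The fiber $C$ of $Y\to L_n^fY$ has $\pi_iC=0$ for $i>n$.
\end{prop}

\begin{proof}
The spectrum $C$ is a sequential colimit of spectra $F(A,Y)$, where $A$ is a generalized Moore spectrum of type $n+1$ with bottom cell in dimension zero \cite[Proposition~7.10]{HoSt}. Fix $A$. A large suspension of $A$ is a suspension spectrum and $F(A,R)=0$, so \eqref{units} shows that $F(A,Y)$ is bounded above.

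Suppose that its top nonzero homotopy group $\pi$ lies in degree $i>n$. As $\pi$ is $p$-power torsion, $K=\Sigma^\infty K(\pi,i)$ is $K(j)$-acyclic for $0\leq j\leq n$ \cite{RW}. Hence $F(K,R)=0$, and by \eqref{units} the homotopy of $F(K,Y)$ lies in negative degrees. Since $A$ is connective, $[K,F(A,Y)]=0$. But the composite $K\to\Sigma^iH\pi\to F(A,Y)$ is nonzero on $\pi_i$.
\end{proof}

\begin{prop}\label{Exponents}
The $G$-spectra $F(MU,L_n^fY)$ and $F(MSU,L_n^fY)$ have exponents at most $n+1$ and $n+3$, respectively.
\end{prop}

\begin{proof}
The chromatic tower of $L_n^fY$ has $n+1$ layers $M_i^fY$. The layer $M_0^fY$ is rational, and rational $G$-spectra have exponent at most 1. For $i\geq1$, applying the Bousfield-Kuhn functor \cite{Bou,Kuhn} to \eqref{units} gives an equivariant equivalence $L_{T(i)}Y\simeq L_{T(i)}R$. Hence $M_i^fY\simeq M_i^fR$ is an equivariant $E$-module. By Corollary~\ref{MUfree}, each $F(MU,M_i^fY)$ has exponent at most 1. This proves the first claim.

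Let $\eta$ be the Hopf map. Since $\pi_3MSU=0$, the spectrum $MSU$ is a retract of $MSU\smsh C(\eta^3)$. The latter has a filtration whose three layers are suspensions of $MSU\smsh C\eta$. This is the $c_1$-spherical bordism spectrum of Conner and Floyd, which is a retract of $MU$ (see \cite{CP}). So $F(MSU\smsh C(\eta^3),L_n^fY)$ is bifiltered, with a $3\times(n+1)$ array of layers of exponent at most 1. The total filtration has $n+3$ layers, each the wedge of a diagonal of this array.
\end{proof}

\subsection{Euler classes}

\begin{thm}\label{Vanishing}
Let $N$ be $\Sigma^{2n+2}MU$ or $\Sigma^{2n+4}MSU$, with trivial action. Then every composite of $G$-maps $S^0\to N\to\Sigma Y$ is null.
\end{thm}

\begin{proof}
Write $N=\Sigma^jB$, where $j=2n+1+c$ and $(B,c)$ is $(MU,1)$ or $(MSU,3)$. Since $N$ is $j$-connective, the first map extends over $T^j$. Since $N$ is a $B$-module, it extends over $T^j\smsh B$. The second map is nonequivariantly null, as $N$ has even cells and $\Sigma Y$ has odd homotopy. So the composite extends to a $G$-map
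\[ T^{j+1}\smsh B=T^{n+c}\smsh T^{n+2}\smsh B\rtarr\Sigma Y. \]
By \eqref{ghost} and Proposition~\ref{Exponents}, its restriction to $T^{n+2}\smsh B$ becomes null in $\Sigma L_n^fY$, and so lifts to $\Sigma C$. But $T^{n+2}\smsh B$ is $(n+2)$-connective, while $\Sigma C$ has no homotopy above degree $n+1$. Therefore the restriction is null.
\end{proof}

\begin{cor}\label{Euler}
If $M'$ is a complex representation of dimension $n+1$, then $(\lambda_{-1}M')_\R$ is $R$-orientable. If $M'$ is a special unitary representation of dimension $n+2\equiv0\pmod4$, then the element of $RO(G)$ with complexification $\lambda_{-1}M'$ is $R$-orientable.
\end{cor}

\begin{proof}
Call the element in question $V$. The Euler class of $M'$ in $MU$ or $MSU$ is a $G$-map $S^0\to N$. Use the orientation $MU\to KU$, Bott periodicity, and realification in the first case. Use the orientation $MSU\to KO$ and 8-fold periodicity in the second \cite{CF}. Either way we get a map $N\to KO$ that takes the Euler class to the class of $\pm V$ in $KO^0(BG)$. It lifts to $bso$, and we compose with the $J$-homomorphism $bso\to\Sigma\tau_{\geq1}gl_1S^0\to\Sigma Y$.

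The resulting point of $(\Omega^\infty\Sigma Y)^{hG}$ classifies the equivariant $R$-module $S^{\pm V}\smsh R$, together with its preferred generator of $\pi_0$. By Theorem~\ref{Vanishing}, this point lies in the base component.
\end{proof}

\begin{prop}\label{Sufficient}
Every element of $\Lambda_G$ is a periodicity, and those of dimension zero are $E$-orientable. Furthermore, $V_G$ is $E[1/s]$-orientable for every $s$ in the maximal ideal of $S$.
\end{prop}

\begin{proof}
Consider the generators in Proposition~\ref{Generators}. Corollary~\ref{Euler} orients (1) and (3). The $j$th power map $S^L\to S^{L^j}$ has degree $j$, and dividing by $j$ orients (2). The norm of a unit in $\pi_2E$ is a unit of degree $2\rho$. If $p=2$, the norm from $C_2$ of a unit of degree $1+\sigma$ (Theorem~\ref{HahnShi}) has degree $\rho$. For the last claim, Corollary~\ref{Euler} with $n=h-1$ orients $(\lambda_{-1}M)_\R$, and we apply Proposition~\ref{VG}.
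\end{proof}

It remains to show that $V_G$ is not a periodicity of $E$ itself. Periodicities persist when $k$ is enlarged, so {\it in Sections~\ref{sec:Lefschetz}--\ref{sec:Q8} we assume that $k$ is uncountable.}

\section{Lefschetz numbers}\label{sec:Lefschetz}

In this section, $S$ is any complete local Noetherian $W$-algebra with residue field $k$, and $\gamma$ is a $W$-algebra automorphism of $S$. From now on, $q$ runs through the powers of $p$.

\begin{defn}
We call $\gamma$ {\bf isolated} if, for each $q$, the maximal ideal is the only prime of $S$ containing $p$ and all of the elements $\gamma^qs-s$.

Let $\cM(S,\gamma)$ be the abelian category of finitely generated, $p$-power torsion $S$-modules with a $\gamma$-semilinear automorphism, such that each simple subquotient is $k$ with the identity automorphism.
\end{defn}

Choose a presentation $S=A/I$, where $A=W[[t_1,\dots,t_r]]$ and $r$ is minimal.

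\begin{prop}\label{Lift}
If $\gamma$ is isolated, then it lifts to an isolated automorphism of $A$. If $pS=0$, the lift may be chosen to preserve the ideal $(t_1,\dots,t_r)$.
\end{prop}

\begin{proof}
Choose lifts $g_i\in A$ of the $\gamma(t_i)$, and finitely many $f_a\in I$ that generate the image of $I$ in $A/p$. If $pS=0$, take all of them in $(t)$. Define
\[ \gamma(t_i)=g_i+\sum_{a,\mu}c_{i,a,\mu}\,t^\mu f_a, \]
summing over all monomials $t^\mu$. Here the $c_{i,a,\mu}\in W$ are chosen so that, modulo $p$, they are algebraically independent over the countable field generated by the coefficients of the $g_i$ and $f_a$. By the minimality of $r$, this is an automorphism of $A$.

Work modulo $p$, and suppose that the lift is not isolated. Then there is a nonzero arc in $(\tau k[[\tau]])^r$ that is fixed by some $\gamma^q$. Let $\xi_j$, for $j\in\Z/e$, be the distinct arcs of its orbit. None lies in the zero locus of $I$, since $\gamma$ is isolated on $S$.

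Let $c$ be the finite set of coefficients $c_{i,a,\mu}$ with $|\mu|<e$. Let $k_1$ be the field generated by the remaining ones and by the coefficients of the $g_i$ and $f_a$. Take $r$-tuples of variables $x_j$, for $j\in\Z/e$, and let $A'$ be the localization of $k_1[[x]][c]$ at the ideal generated by all of the $x_j$. It has dimension $er$. The substitution $x_j\mapsto\xi_j$ defines a map $A'\to k[[\tau]]$, whose kernel $\fq$ is a nonmaximal prime.

Now $\fq$ contains the $er$ components of the tuples $x_{j+1}-\gamma(x_j)$, which are affine linear in $c$. Their linear parts are independent over the residue field of $\fq\cap k_1[[x]]$. This is because polynomials of degree less than $e$ take arbitrary values at the $e$ points $\xi_j$, and some $f_a$ is nonzero at each $\xi_j$. So $\fq$ has height at least $er$, a contradiction.
\end{proof}

Assume that $\gamma$ is isolated, and fix such a lift.

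\subsection{Residues}

Let $\psi=\gamma^q$. Then $B=A/(t_i-\psi t_i)$ is finite and free over $W$, and the Grothendieck residue (see \cite{Lipman}) gives a $W$-linear map
\[ \int\colon B\rtarr W,\qquad \int b=\operatorname{Res}\begin{bmatrix}b\,dt_1\cdots dt_r\\ t_1-\psi t_1,\dots,t_r-\psi t_r\end{bmatrix}. \]
If $t'$ is another system of coordinates, then $t'-\psi t'=J\cdot(t-\psi t)$ for a matrix $J$ that equals the Jacobian over $B$. By the transformation law for residues, $\int$ does not depend on the coordinates. In particular, $\int\gamma(b)=\int b$.

Let $N$ be a finitely generated $A$-module and $\Phi$ a $\psi$-semilinear endomorphism. Lift $\Phi$ to matrices $\Phi_i$ on a finite free resolution, and put
\[ \Tr(\Phi\mid N)=\sum_i(-1)^i\int\tr\Phi_i\ \in W. \]
This is the local term in the Woods Hole fixed point formula. The integrand is the trace of a linear endomorphism of the perfect $B$-complex $B\otimes^{\mathbb L}_AN$. So $\Tr$ is well defined, is linear in $\Phi$, and is additive on exact sequences. By linearity it vanishes on $p$-power torsion modules.

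If $\psi t=Ct$ for a matrix $C$ over $A$, then the Koszul resolution and the transformation law give
\begin{equation}\label{point}
\Tr\big(\psi\mid A/(t)\big)=\int\det(1-C)=1.
\end{equation}
Over $\Omega$, the residue is the sum of the local residues at the points $\zeta\colon B\to\Omega$. Accordingly $\Tr=\sum_\zeta\Tr_\zeta$, where $\Tr_\zeta$ is defined in the same way over the completion of $A\otimes_W\Omega$ at $\zeta$. It has the same properties, including \eqref{point} for the residue field at $\zeta$.

\subsection{Torsion modules}

Let $\cW$ be the ring of sequences $(w_q)_q$ in $W$, modulo those that tend to zero. It is a torsion-free $W$-algebra, and $\Z\cap p\cW=p\Z$.

\begin{thm}\label{ell}
If $\gamma$ is isolated, there is a homomorphism $\ell\colon K_0\cM(S,\gamma)\to\cW$ such that
\begin{enumerate}
\item $\ell[N/p]=(\Tr(\gamma^q\mid N))_q$ whenever $N/p\in\cM(S,\gamma)$ is the reduction of a finitely generated, $W$-flat $S$-module $N$ with $\gamma$-action, and
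\item $\ell[k]=1$ if $pS=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider first a finite free $A/p$-module with a $\gamma$-semilinear endomorphism. Lift the endomorphism to $\Phi$ on a free $A$-module. We claim the Dwork-type congruence
\[ \Tr\big((\Phi+p\Psi)^q\big)\equiv\Tr(\Phi^q)\pmod{pq} \]
for any $\gamma$-semilinear $\Psi$. Expand the left side into words of length $q$ in the letters $\Phi$ and $p\Psi$. A word whose letters have matrices $C_1,\dots,C_q$ contributes
\[ \int\tr\big(C_1\,\gamma(C_2)\cdots\gamma^{q-1}(C_q)\big). \]
This is unchanged by rotating the word, because $\int$ is $\gamma$-invariant and $\gamma^q$ is the identity on $B$. If a word other than $\Phi^q$ has stabilizer of order $p^j$, then it contains $p\Psi$ at least $p^j\geq j+1$ times. Its orbit has $q/p^j$ elements, so contributes a multiple of $pq$. This proves the claim.

Thus $\Tr(\Phi^q)\in W/pq$ does not depend on the lift. It is additive on exact sequences of free modules, as one sees by choosing block triangular lifts. Since $A/p$ is regular, the resolution theorem extends it to all finitely generated $A/p$-modules with a semilinear endomorphism. D\'evissage extends it to $p$-power torsion modules. These values, for all $q$, define $\ell$.

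A free resolution of a $W$-flat module $N$ reduces to a free resolution of $N/p$, which gives (1). The same reasoning for $A/(t)$, with \eqref{point}, gives (2).
\end{proof}

\section{Tate Euler characteristics and cyclic groups}\label{sec:cyclic}

We return to $S=\pi_0E^{hG}$, and write $P=P_G$. Let $\gamma\in\St$ commute with $G$ and satisfy $\gamma^q\to1$. It acts on $S$, and we put $\cM=\cM(S,\gamma)$. For an $S$-module $N$, write $\gr N=\bigoplus_j\fn^jN/\fn^{j+1}N$.

\subsection{Euler characteristics}\label{sec:Euler}

We consider modules $Y$ over $\tau_{\geq0}E$ with commuting actions of $G$ and $\gamma$. We only need those that are built by finitely many shifts and cofibers from the spectra $G/H_+\smsh\tau_{\geq2t}E$, and from Eilenberg-Mac~Lane spectra on subquotients of finite sums of modules $\Z[G/H]\otimes E_{2t}$.

For these, $\pi_nY^{tG}$ lies in $\cM$. This is clear in the Eilenberg-Mac~Lane case, since $\gamma$ has $p$-power order on each $E_{2t}/\fm^j$. In the other case, the groups $\pi_n(\tau_{\geq2t}E)_{hH}$, $\pi_n(\tau_{<2t}E)^{hH}$, and $\pi_nE^{hH}$ have finite filtrations by subquotients of the homology or cohomology of $H$ with coefficients in $E_*$, the last by Proposition~\ref{S}. These filtrations also show that the norm map for $\tau_{\geq2t}E$ is an isomorphism on homotopy after inverting $p$.

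If $\dim V=0$, then $\pi^G_V\tau_{\geq0}E=\pi_V^GE$. Since $G$ acts freely on the unit sphere of $U$, the Euler class $a_U$ is invertible on Tate spectra. So a class $u\in\pi^G_{j(d-U)}E$ gives a natural $S$-linear map
\begin{equation}\label{shift}
u\,a_U^{-j}\colon\pi_nY^{tG}\rtarr\pi_{n+jd}Y^{tG},
\end{equation}
which is an isomorphism if $u$ is a unit. Define
\[ \chi(Y)=\sum_{0\leq n<P}(-1)^n[\pi_nY^{tG}]\in K_0\cM. \]

\begin{prop}\label{Additive}
The class $\chi$ is additive on cofiber sequences. If $c_j$ is the number of $2j$-cells of the spectrum $X$ of Proposition~\ref{X}, then for all $t$,
\[ \sum_jc_j\,\chi(\tau_{\geq2t-2j}E)=0. \]
\end{prop}

\begin{proof}
By Propositions~\ref{VG} and~\ref{Sufficient}, $pV_G$ has an orientation $u$. It makes the long exact sequence of a cofiber sequence periodic with period $P$. Since $\gamma u$ is another orientation, $\gamma u\in(1+\fn)u$. So the isomorphisms between the kernels in degrees $n$ and $n+P$ commute with $\gamma$ after applying $\gr$. These kernels therefore have the same class, and additivity follows.

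The cell filtration of $X$ gives short exact sequences on $E_*$. It thus filters $\tau_{\geq2t}(E\smsh X)$, with $c_j$ layers $\Sigma^{2j}\tau_{\geq2t-2j}E$. But $\tau_{\geq2t}(E\smsh X)$ is induced, so its Tate spectrum vanishes.
\end{proof}

\subsection{The defect}

Let $\cU$ be the complement of the closed point in $\Spec S$. Suppose that $N$ and $N'$ are finitely generated $S$-modules and $\theta\colon N|_\cU\to N'|_\cU$ is an isomorphism. Let $N''\subset N\oplus N'$ consist of the pairs that correspond under $\theta$. The two projections from $N''$ have kernels and cokernels of finite length. Let $i$ and $i'$ be the length of the cokernel minus the length of the kernel for these projections, and put $\ind\theta=i'-i$.

The index is additive under composition and vanishes on isomorphisms defined over $S$. It is unchanged if $N''$ is replaced by a submodule of finite colength. If $N,N'\in\cM$ and $\theta$ commutes with $\gamma$, then
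\begin{equation}\label{index}
[N']=[N]+\ind(\theta)\,[k].
\end{equation}

Now let $N_n=\pi_n(\tau_{\geq2}E)^{tG}$. By Propositions~\ref{S} and~\ref{Sufficient}, $V_G$ has orientations locally on $\cU$. Any two differ by a section of $1+\fn$. Hence the maps \eqref{shift} glue to canonical isomorphisms
\[ \theta\colon\gr N_n|_\cU\rtarr\gr N_{n+P/p}|_\cU. \]
Being canonical, they commute with $\gamma$.

\begin{defn}
The {\bf defect} of $G$ is the integer
\[ \nu_G=\sum_{0\leq n<P/p}\ \sum_{j=1}^{p-1}\ind\big(\theta^j\colon\gr N_n|_\cU\to\gr N_{n+jP/p}|_\cU\big). \]
\end{defn}

The defect does not depend on $\gamma$. Since $P/p$ is even, \eqref{index} gives
\begin{equation}\label{defect}
\chi(\tau_{\geq2}E)=p\sum_{0\leq n<P/p}(-1)^n[N_n]+\nu_G[k].
\end{equation}

\begin{prop}\label{DefectZero}
If $V_G$ is a periodicity, then $\nu_G=0$.
\end{prop}

\begin{proof}
Let $u\in\pi_{V_G}^GE$ be a unit, with underlying class $w\in(E_0^G)^\times$. Comparison with the local orientations shows that $w$ is an invertible section of $S/\fn$ on $\cU$, and that $u$ induces $w\theta$ there. So $\ind(w\theta)=0$. By Proposition~\ref{S}, some power of $w$ is a unit of $S/\fn$, so $\ind w=0$. Hence $\ind\theta=0$ in every degree.
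\end{proof}

\subsection{The defect of a cyclic group}

Let $G$ be cyclic. Choose a totally ramified field $\bF\subset D$ of degree $h$ that contains $G$. Such a field exists because every extension of degree $h$ embeds in $D$, and by the Skolem-Noether theorem. Let $\varpi$ be a uniformizer of $\bF$, and take $\gamma=\exp(p^2\varpi)$.

For $g\in G$, the element $\gamma^qg$ generates $\bF$, since its logarithm does. By Proposition~\ref{CM}, $\gamma$ is isolated on $S$, so Theorem~\ref{ell} applies. Note that $\gamma^qg$ acts on $E_*$ by a map that is $\gamma^q$-semilinear over $S$. We write $\Tr(g\mid N)\in\cW$ for the sequence $(\Tr(\gamma^qg\mid N))_q$.

\begin{prop}\label{Trace}
For each $g\in G$ there is an element $O_g\in1+p\cW$ such that
\[ \sum_{t\geq0}\Tr(g\mid E_{-2t})\,z^t=\frac{O_g}{\det(1-zg\mid M)}. \]
\end{prop}

\begin{proof}
We use the following theorem of Gross and Hopkins \cite[Sections~22--23]{GH}. On the rigid generic fiber of $\operatorname{Spf}E_0$, the line bundle $E_{-2}$, which is the Lie algebra of the universal deformation, has an $h$-dimensional space of sections on which $\St$ acts through the simple module of $D\otimes W[1/p]$. These sections have no common zero, and they define an \'etale map to projective space.

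Over $\Omega$ the space has a basis $w_\alpha$, indexed by the embeddings $\alpha\colon\bF\to\Omega$, with $xw_\alpha=\alpha(x)w_\alpha$ for $x\in\mathcal O_\bF^\times$. (The opposite convention for the action inverts all eigenvalues. This is harmless, as $M$ is self-dual.)

Let $x=\gamma^qg$. By Proposition~\ref{CM}, its fixed scheme in $\Spec E_0$ is finite over $W$. The $\alpha(x)$ are distinct, so at a fixed $\Omega$-point $\xi$ exactly one $w_\alpha$ is nonzero. Call $\alpha$ the type of $\xi$. Then the $w_\beta/w_\alpha$, for $\beta\neq\alpha$, are formal coordinates at $\xi$, and $w_\alpha^t$ generates $E_{-2t}$ there.

The completion of $E_{-2t}$ at a point $\zeta$ is the sum of its completions at the points of $\Spec E_0$ above $\zeta$. The map $x$ permutes these summands, and only the fixed ones contribute to $\Tr_\zeta$. Apply $\Tr_\zeta$ to the Koszul complex on the coordinates at $\xi$, and use \eqref{point}. This shows that $\xi$ contributes
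\[ \frac{\alpha(x)^t}{\prod_{\beta\neq\alpha}\big(1-\beta(x)/\alpha(x)\big)}. \]
The sum of these expressions over $\alpha$ is the complete symmetric polynomial of degree $t$ in the $\alpha(x)$. As $q\to\infty$, it tends to the coefficient of $z^t$ in $\det(1-zg\mid M)^{-1}$.

It remains to count fixed points (compare \cite{Strauch}). Since $\bF$ is totally ramified, the Galois group of $\Omega$ over $W[1/p]$ permutes the types transitively. So there is the same number $O_{g,q}$ of fixed points of each type. The pro-$p$ group $1+\varpi\mathcal O_\bF$ acts on those of type $\alpha$. A point fixed by this whole group is a deformation as a formal $\mathcal O_\bF$-module of height one, with structure map $\alpha$, and there is exactly one such deformation \cite[Section~12]{GH}. Thus $O_{g,q}\equiv1\pmod p$, and we put $O_g=(O_{g,q})_q$.
\end{proof}

Write $\Hb(N)=[\hat H^0(G;N)]-[\hat H^1(G;N)]\in K_0\cM$ for the Herbrand class. Put $c(1)=0$, and put $c(g)=\frac1{|G|}\big(i+\frac1{p-1}\big)$ if $g$ has order $p^i>1$.

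\begin{prop}\label{Herbrand}
For $N=E_{-2t}$, we have $\ell\Hb(N)=\sum_gc(g)\Tr(g\mid N)$ in $\cW[1/p]$.
\end{prop}

\begin{proof}
Both sides are additive on $\gamma$-stable $S[G]$-subquotients of $N$. Both vanish on torsion subquotients: for $\Hb$, filter by modules killed by $p$ with trivial $G$-action. So we may replace $N$ by the kernel $N^{(j)}$ of the $p^j$th cyclotomic polynomial in a generator $g_0$ of $G$. Let $|G|=p^n$. Then $\Hb(N^{(0)})=n[N^{(0)}/p]$, while for $j\geq1$,
\[ (p^j-p^{j-1})\Hb(N^{(j)})=-(p^j-p^{j-1})[N^{(j)}/(1-g_0)]=-[N^{(j)}/p]. \]
On the other side, the sum of $c$ over a subgroup $H$ of order $p^i$ is $ip^i/|G|$. So $\sum c(g)g$ has trace $i$ on $\Q[G/H]$. Being invariant under automorphisms of $G$, it acts on each $\Q(\zeta_{p^j})$ by a rational scalar. That scalar is therefore $n$ for $j=0$ and $-1/(p^j-p^{j-1})$ for $j\geq1$. Now apply Theorem~\ref{ell}(1).
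\end{proof}

\begin{thm}\label{CyclicDefect}
If $G$ is cyclic, then $\nu_G$ is prime to $p$.
\end{thm}

\begin{proof}
Put $b_t=\ell\chi(\tau_{\geq-2t}E)$. By additivity, $b_t-b_{t-1}=\frac P2\,\ell\Hb(E_{-2t})$. So Propositions~\ref{Trace} and~\ref{Herbrand} give
\[ (1-z)\sum_{t\geq0}b_tz^t=b_{-1}+\frac P2\sum_{g\neq1}\frac{c(g)\,O_g}{\det(1-zg\mid M)}. \]
By Proposition~\ref{Additive}, the series $\sum b_tz^t$ becomes a polynomial after multiplication by an integer polynomial whose value at 1 is $\sum c_j\neq0$. Clear denominators and set $z=1$. The left side vanishes, and so
\[ b_{-1}=-\sum_{g\neq1}\frac{P\,c(g)}{2\deg(1-g)}\,O_g. \]
If $g$ has order $p^i$, the coefficient of $O_g$ is $\big(i+\frac1{p-1}\big)p^{\,f-1-f/p^{i-1}}$. For the $p-1$ elements of order $p$, this is $1/(p-1)$. For $i\geq2$ it is a $p$-adic integer, and the number of elements of order $p^i$ is divisible by $p$. Hence $\ell\chi(\tau_{\geq2}E)=b_{-1}\equiv-1\pmod{p\cW}$. By \eqref{defect}, $p$ does not divide $\nu_G$.
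\end{proof}

\section{The defect of $Q_8$}\label{sec:Q8}

Let $p=2$, $G=Q$, and $S=S_Q$. The centralizer of $Q$ in $D$ is a division algebra of degree $m$. Choose a totally ramified subfield $\bF$ of degree $m$ in it, with uniformizer $\varpi$, and take $\gamma=\exp(4\varpi)$. This field is too small for $\gamma$ to be isolated on $S$. We will instead restrict to the locus where $\bQ$ does not act freely.

By Theorem~\ref{HahnShi}, we have $S_Z=E_0$. Let $\ft\subset S$ be the image of the transfer $\tr_Z^Q\colon E_0\to S$. It is a proper, $\gamma$-stable ideal. Let $\cM_0\subset\cM$ be the Serre subcategory of modules killed by a power of $\ft$.

\begin{prop}\label{ellQ}
There is a homomorphism $\ell\colon K_0\cM_0\to\cW$ with $\ell[k]=1$.
\end{prop}

\begin{proof}
By d\'evissage and Theorem~\ref{ell}(2), it is enough to show that $\gamma$ is isolated on $S/(2,\ft)$. Let $\xi$ be a geometric point of $\Spec E_0$ over a prime that contains $2$, $\ft$, and all $\gamma^qs-s$. Then $\sum_{g\in\bQ}\xi g=0$. By the independence of characters, $\xi$ is fixed by some $g\in Q$ of order 4. By Proposition~\ref{CM}(1), it is also fixed by $\gamma^{4q}$. These two elements generate the field $\bF(g)$ of degree $h$, so Proposition~\ref{CM}(2) applies.
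\end{proof}

\subsection{A localization sequence}

Let $\cJ$ be the category of finitely generated $E_0/2$-modules with commuting semilinear actions of $\bQ$ and $\gamma$, whose underlying $S$-module lies in $\cM$. For $J\in\cJ$, the higher cohomology of $\bQ$ with coefficients in $J$ is killed by $\ft$. So $J\mapsto J^\bQ$ is an exact functor $\cJ\to\cM/\cM_0$.

Let $\cC$ be the category of pairs $(N,J)\in\cM\times\cJ$ equipped with a map $N\to J^\bQ$ whose kernel and cokernel lie in $\cM_0$. It is abelian, with kernels and cokernels formed in each component. It contains $\cM_0$ as the pairs $(N,0)$.

\begin{prop}\label{Localization}
The sequence $K_0\cM_0\to K_0\cC\to K_0\cJ$ is exact, and the kernel of the first map is killed by 4.
\end{prop}

\begin{proof}
The exact functor $(N,J)\mapsto J$ has the fully faithful right adjoint $J\mapsto(J^\bQ,J)$, so $\cC/\cM_0\simeq\cJ$. Quillen's localization theorem \cite{Quillen} gives exactness, and identifies the kernel with the image of $\partial\colon K_1\cJ\to K_0\cM_0$. By naturality for the functor $(N,J)\mapsto N$, this boundary map is the composite
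\[ K_1\cJ\xrightarrow{(-)^\bQ}K_1(\cM/\cM_0)\rtarr K_0\cM_0. \]
Filter $\F_2[\bQ]$ by four trivial modules. Modulo $\cM_0$, this filters the forgetful functor $J\cong(J\otimes\F_2[\bQ])^\bQ$ by four copies of $J^\bQ$. By the additivity theorem, four times the first map is induced by the forgetful functor. It therefore factors through $K_1\cM$, and $4\partial=0$.
\end{proof}

For $Y$ as in Section~\ref{sec:Euler}, the restriction map defines a pair
\[ \Pi_nY=(\pi_nY^{tQ},\pi_nY^{tZ}), \]
and we check that it lies in $\cC$. The second component is a module over $S_Z=E_0$ and is killed by $\tr_1^Z(1)=2$. If $s=\tr_Z^Q(b)$, then $sy=\tr(b\res y)$ for $y\in\pi_nY^{tQ}$, and $sy'=\res\tr(by')$ for $\bQ$-invariant $y'\in\pi_nY^{tZ}$. So $\ft$ kills the kernel and the cokernel.

The ideal $\fn$ acts as zero on objects of $\cJ$, so $[(N,J)]=[(\gr N,J)]$ in $K_0\cC$. The proof of Proposition~\ref{Additive} therefore applies to
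\[ \tilde\chi(Y)=\sum_{0\leq n<P_Q}(-1)^n[\Pi_nY]\in K_0\cC. \]
That is, $\tilde\chi$ is additive, and the linear relation of Proposition~\ref{Additive} holds for it, also after smashing with $Q/H_+$.

\subsection{Comparison with the cyclic subgroups}

\begin{prop}\label{Brauer}
For $Y=\tau_{\geq2t}E$, the following class in $K_0\cC$ is torsion:
\[ \delta(Y)=2\tilde\chi(Y)+\tilde\chi(Q/Z_+\smsh Y)-\sum_{|H|=4}\tilde\chi(Q/H_+\smsh Y). \]
\end{prop}

\begin{proof}
Work in $K_0\cC\otimes\Q$, and regard modules as Eilenberg-Mac~Lane spectra. If $2N=0$, then the induced module $\F_2[Q]\otimes N$ is filtered by eight copies of $N$. So $\tilde\chi$ vanishes on torsion modules. For a permutation lattice $A$, it follows that $\tilde\chi(A\otimes E_{2t})$ depends only on $A\otimes\Q$. The isomorphism
\[ \Q^2\oplus\Q[Q/Z]\cong\bigoplus_{|H|=4}\Q[Q/H] \]
now gives $\delta(E_{2t})=0$. Hence $\delta(\tau_{\geq2t}E)$ is independent of $t$. By the linear relation, it is killed by $\sum c_j$.
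\end{proof}

\begin{thm}\label{QDefect}
The defect $\nu_Q$ is odd.
\end{thm}

\begin{proof}
Let $Y=\tau_{\geq2}E$ and $J_n=\pi_nY^{tZ}$. For $Z\leq H\leq Q$, put
\[ \Pi_n^H=\Pi_n(Q/H_+\smsh Y)=\big(\pi_nY^{tH},\ \F_2[Q/H]\otimes J_n\big). \]
The structure map is the restriction $\pi_nY^{tH}\to J_n^H$. Note that $P_H=2^h|H|$. Let $B_H$ and $B'_H$ be the sums of the classes $(-1)^n[\Pi_n^H]$ over $0\leq n<P_H$ and over $0\leq n<P_H/2$, respectively.

Since $S_Z=E_0$, the representation $2V_Z$ has a unique orientation. It is fixed by $\gamma$ and by each element of $Q$, as these act on $E$ by $Z$-equivariant ring maps. So it induces isomorphisms $\upsilon\colon J_n\to J_{n+P_Z}$ in $\cJ$. Again by uniqueness, the map \eqref{shift} for an orientation of $2V_H$ restricts to $\upsilon^{|H|/2}$. After taking $\gr$ over $S_H$ in the first component, we obtain isomorphisms in $\cC$. Thus $[\Pi^H_{n+P_H}]=[\Pi_n^H]$ and $\tilde\chi(Q/H_+\smsh Y)=[Q:H]B_H$. By Proposition~\ref{Brauer},
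\begin{equation}\label{BrauerB}
B_Q+2B_Z-\sum_{|H|=4}B_H\quad\text{is torsion}.
\end{equation}

Now let $|H|\geq4$. In the same way, the local orientations of $V_H$ restrict to $\upsilon^{|H|/4}$. Use this map to identify the second components of $\Pi_n^H$ and $\Pi^H_{n+P_H/2}$. In the definition of $\ind\theta$ for the group $H$, replace $N''$ by the submodule of pairs whose entries have the same image in $J_n$. It has finite colength, and with the common second component it forms an object of $\cC$. The two projections are then maps in $\cC$ whose kernels and cokernels are modules of finite length in $\cM_0$. So \eqref{index} and \eqref{defect} hold in $K_0\cC$:
\[ B_H=2B'_H+\nu_H[k]\qquad(|H|\geq4). \]

Put $y=B'_Q+B_Z-\sum_{|H|=4}B'_H$ and $\nu=\nu_Q-\sum_{|H|=4}\nu_H$. By \eqref{BrauerB}, the class $2y+\nu[k]$ is torsion. Let $z=\sum_{0\leq n<P_Z}(-1)^n[J_n]\in K_0\cJ$. We have $[\F_2[Q/H]\otimes J_n]=[Q:H][J_n]$, so the image of $y$ in $K_0\cJ$ is
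\[ 2z+4z-3\cdot2z=0. \]
By Proposition~\ref{Localization}, $y$ comes from some $y_0\in K_0\cM_0$, and $2y_0+\nu[k]$ is torsion in $K_0\cM_0$. Proposition~\ref{ellQ} gives $\nu\in2\cW$, so $\nu$ is even. The three defects $\nu_H$ are odd by Theorem~\ref{CyclicDefect}. Hence $\nu_Q$ is odd.
\end{proof}

\section{Periodicity lattices}\label{sec:lattices}

\begin{proof}[Proof of Theorem~\ref{Main}]
The case of the trivial group is clear, and $\Lambda_G\subset\LL_G$ by Proposition~\ref{Sufficient}. Let $V\in\LL_G$. Then $\dim V$ is even, and by induction $\eta_H(V)\in\Z$ for all proper subgroups $H$. Suppose that $\eta_G(V)\in\Z[1/p]$ is not an integer. Replacing $V$ by a multiple, we may assume that $\eta_G(V)\equiv1/p\pmod\Z$. Then $V-V_G\in\Lambda_G$ by Proposition~\ref{VG}, so $V_G$ is a periodicity. By Proposition~\ref{DefectZero} we have $\nu_G=0$. This contradicts Theorem~\ref{CyclicDefect} or Theorem~\ref{QDefect}.
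\end{proof}

Any finite $G\leq\St$ has a normal Sylow $p$-subgroup $G_p$, and $G/G_p$ is a cyclic group acting faithfully on the line $k\otimes E_2$.

\begin{prop}\label{General}
For any finite $G\leq\St$, an element $V\in RO(G)$ is a periodicity if and only if its restriction to $G_p$ is a periodicity and $G$ acts trivially on $k\otimes\pi_0(S^{-V}\smsh E)$.
\end{prop}

\begin{proof}
We may assume that $\dim V$ is even. Then $V$ is a periodicity exactly when the $W$-linear map from $\pi_V^GE$ to this line is onto. Now use that $\pi_V^GE=(\pi_V^{G_p}E)^{G/G_p}$, and that taking invariants for $G/G_p$ is exact.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Period}]
For $1\neq H\leq G_p$, the sum $\sum_{1\neq g\in H}\deg(1-g)^{-1}$ has $p$-adic valuation $-f$, because the $p-1$ elements of order $p$ dominate. So $2j\in\Lambda_{G_p}$ if and only if $p^f|G_p|$ divides $j$. The other condition in Proposition~\ref{General} says that $[G:G_p]$ divides $j$.
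\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainQ}]
Comparing characters shows that the nonzero generators of type (1) in Proposition~\ref{Generators} are the $2^{m+1}(1-\sigma_i)$. On $2^{h+2}+2^{m-1}(4+\QH)$, the invariants $\eta_H$ for $|H|=2,4,8$ are $1$, $1+2^m$, and $1+3\cdot2^{m-1}$. As $\eta_Z=1$, this element can replace generator (3). The five generators are linearly independent.

Modulo $\rho$ we have $4+\QH=\sum_i(1-\sigma_i)$. So $RO(Q)/\rho$ has the basis $1$, $1-\sigma_1$, $1-\sigma_2$, and $y=2^{m+3}+4+\QH$. The remaining relations are generated by $2^{m+1}(1-\sigma_1)$, $2^{m+1}(1-\sigma_2)$, $2^{m-1}y$, and $2^{m+1}y-2^{h+4}$. This gives the stated quotient.
\end{proof}

\begin{eg}
For $C_4$ at height 2, the lattice is generated by $\rho$, $32$, and $14+2\sigma$. The quotient $\Z/32\oplus\Z/2$ agrees with the Picard group computed in \cite{BBHS}.
\end{eg}

\begin{eg}
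For $Q_8$ at height 2, the last generator in Theorem~\ref{MainQ} is $20+\QH$. The product of the corresponding unit with $a_\QH$ is detected in $H^4(Q_8;E_{24})$, the bidegree of $\bar\kappa$. Corollary~\ref{Period} gives the familiar periods $64$ for $Q_8$ and $192$ for $G_{24}$.
\end{eg}

\begin{eg}
For $Q_8$ at height 6, the lattice is generated by $\rho$, the three elements $16-16\sigma_i$, and $272+4\QH$. The least integer period is $1024$.
\end{eg}

\begin{eg}
For $C_8$ at height 4, the period $256$ is the least possible. For $C_9$ at height 6 and $p=3$, the least period is $486$. In particular, the 972-periodicity predicted in \cite[Conjecture~0.1]{BR} holds.
\end{eg}

\end{document}
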